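\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Second order regularity for the parabolic $\infty$-Laplace equation]
{Sharp second order Sobolev regularity for the parabolic
$\infty$-Laplace equation in dimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\le3$ and let $u$ be a continuous viscosity solution of
\[
u_t-\Delta_\infty u=f
\]
in an open set $\Omega\subset\R^n\times\R$. Here $f=0$ or, more generally,
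$f$ is continuous, its spatial gradient is locally bounded and its spatial
Hessian is a Radon measure. With no assumption on initial or boundary values,
we show three facts.
\begin{enumerate}
\item[(i)] The spatial Hessian $D^2u$ lies locally in weak $L^{3/2}$, hence in
$L^s_\loc(\Omega)$ for all $s<3/2$. This is optimal: the Hessian of the
solution $|x_1|^{4/3}+\frac{64}{81}t$ is not in $L^{3/2}_\loc$.
\item[(ii)] Both $u_t$ and $D|Du|^2$ lie in $L^2_\loc(\Omega)$, and the
equation holds almost everywhere.
\item[(iii)] At every time, $Du$ has locally bounded variation.
\end{enumerate}
The proof combines an integral identity for the eigenvalues of the Hessian with
a localized Morse inequality.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The $\infty$-Laplacian
\[
\Delta_\infty u=\sum_{i,j=1}^nu_iu_ju_{ij}
\]
was introduced by Aronsson \cite{a67} in the study of optimal Lipschitz
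extensions, and Jensen \cite{j} proved that the Dirichlet problem for
$\Delta_\infty u=0$ is well posed in the viscosity sense. The operator diffuses
only in the direction of the gradient, and the solution
$|x_1|^{4/3}-|x_2|^{4/3}$ from \cite{a84} shows that $\infty$-harmonic functions
need not be $C^2$.

Much is now known about their first derivatives. In the plane, Savin \cite{s}
obtained $C^1$ regularity, Evans--Savin \cite{esa} obtained $C^{1,\alpha}$
regularity, and Xu \cite{x} recently reached the optimal class $C^{1,1/3}$. In
higher dimensions, everywhere differentiability is due to Evans--Smart
\cite{esm}, and $C^{1,\alpha}$ estimates appear in the recent preprints
\cite{oa,n}. At the level of second derivatives, Koch--Zhang--Zhou \cite{kzz1}
proved that $|Du|^\alpha\in W^{1,2}_\loc$ for planar $\infty$-harmonic
functions and all $\alpha>0$. In \cite{kzz2} they proved the same for
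$\alpha>3/2$ when $-\Delta_\infty u=f$ in the plane and $f$ is continuous, of
bounded variation and without zeros. These estimates control the vector
$D^2u\,Du$ rather than the full Hessian.

This paper concerns the evolution equation
\begin{equation}\label{eq}
u_t-\Delta_\infty u=f\quad\text{in an open set }\Omega\subset\R^n\times\R.
\end{equation}
Viscosity solutions are understood as in \cite{cil}, and $D$, $D^2$ always act
on the space variables. For $f=0$, comparison properties, existence,
uniqueness, Lipschitz bounds and large time behavior were studied in
\cite{cw,as,ajk,pv}. Second order Sobolev estimates are available for
parabolic equations of $p$-Laplace type \cite{dpzz,fps}, but they use the
diffusion in all directions that is present when $p<\infty$. To our knowledge
it has remained open, in every dimension $n\ge2$, whether solutions of
\eqref{eq} have integrable second derivatives at all, so that the equation can
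be read pointwise.

We answer this question for $n\le3$, with the optimal exponent. Our assumption
on the source is
\begin{equation}\label{f}
f\in C^0(\Omega),\qquad Df\in L^\infty_\loc(\Omega),\qquad
D^2f\text{ is a Radon measure in }\Omega .
\end{equation}
Write $Q_r=B_r\times(-r,r)$. By translations and the scaling
$(u,f)\mapsto(u(\rho x,\rho^4t),\rho^4f(\rho x,\rho^4t))$, it is enough to
state estimates when $\overline{Q_4}\subset\Omega$. In that case we set
\[
N=1+\|u\|_{L^\infty(Q_4)}+\|f\|_{L^\infty(Q_4)}+\|Df\|_{L^\infty(Q_4)}
+|D^2f|(Q_4).
\]

\begin{thm}\label{main}
Let $n\le3$, let $f$ satisfy \eqref{f}, and let $u\in C^0(\Omega)$ be a
viscosity solution of \eqref{eq}. Then $Du\in L^\infty_\loc(\Omega)$ and the
following hold, the displayed estimates being valid when
$\overline{Q_4}\subset\Omega$.
\begin{enumerate}
\item[(i)] $D^2u\in L^s_\loc(\Omega)$ for every $1\le s<3/2$, and
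\begin{equation}\label{m1}
\big|\{(x,t)\in Q_1:\ |D^2u|>k\}\big|\le C(N)\,k^{-3/2}\qquad\forall k>0.
\end{equation}
\item[(ii)] $u_t$ and $D|Du|^2$ belong to $L^2_\loc(\Omega)$, equation
\eqref{eq} holds almost everywhere, and
\begin{equation}\label{m2}
\int_{Q_1}\big(u_t^2+|D|Du|^2|^2\big)\,dx\,dt\le C(N).
\end{equation}
\item[(iii)] For every $t$, the map $Du(\cdot,t)$ has locally bounded
variation, and
\begin{equation}\label{m3}
\sup_{|t|<1}|D^2u(\cdot,t)|(B_1)\le C(N).
\end{equation}
\end{enumerate}
\end{thm}

The comparison principle holds for \eqref{eq} whatever the sign of $f$. For
this reason the theorem also applies to stationary problems for which
uniqueness is not available.

\begin{cor}\label{stat}
Let $n\le3$, let $U\subset\R^n$ be open, and let $f$ be locally Lipschitz with
$Df\in BV_\loc(U)$. If $u\in C^0(U)$ is a viscosity solution of
$-\Delta_\infty u=f$, then $D^2u$ lies locally in weak $L^{3/2}$,
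$|Du|^2\in W^{1,2}_\loc(U)$, and the equation holds almost everywhere.
\end{cor}

The next two remarks discuss the sharpness and the scope of these results.

\begin{rem}
The function $w(x,t)=|x_1|^{4/3}+\frac{64}{81}t$ solves $w_t=\Delta_\infty w$
classically where $x_1\ne0$. On $\{x_1=0\}$ no smooth function touches $w$ from
above, while a function $\varphi$ touching from below has $D\varphi=0$ and
$\varphi_t>0$. Thus $w$ is a viscosity solution. Since
$|D^2w|=\frac49|x_1|^{-2/3}$, the decay in \eqref{m1} cannot be improved, and
$s=3/2$ is not allowed in Theorem \ref{main} (i).
\end{rem}

\begin{rem}
(i) Corollary \ref{stat} requires more smoothness of $f$ than \cite{kzz2}, so
it does not contain the result of that paper. In exchange it gives the whole
Hessian, covers dimension three, and allows $f$ to vanish or change sign.

(ii) Our argument does not cover $n\ge4$, nor the normalized equation
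$u_t=|Du|^{-2}\Delta_\infty u$ of \cite{jk}. We make no claim about the
continuity of $Du$.
\end{rem}

We now outline the proof. After adding dummy variables we may take $n=3$. In
Section 2 we approximate $u$ by smooth solutions $v=u^\eps$ of
$v_t-\Delta_\infty v-\eps\Delta v=f^\eps$ with uniformly bounded gradients.
This is the parabolic form of the regularization used in \cite{esm,kzz1,kzz2}.

Section 3 contains the estimates that are uniform in $\eps$. Let
$\lambda_1\ge\lambda_2\ge\lambda_3$ be the eigenvalues of $D^2v$.
\begin{itemize}
\item Lemma \ref{identity} is an integral identity for an arbitrary function
$\beta(\lambda_1,\lambda_2,\lambda_3)$. For the functions that we use, every
error created by localization is bounded in terms of $|D^2v|$ and the products
$|\lambda_i\lambda_j|$ with $i\ne j$. The square $|D^2v|^2$, which is too
large to be controlled, never occurs as an error.
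\item The identity contains a cubic term, a multiple of $\det D^2v$. For
$\infty$-harmonic functions the Hessian is never definite, so
$\det D^2v\le0$ where $\lambda_2>0$. No such sign is available for
\eqref{eq}. We replace it by an inequality in the mean, Lemma \ref{morse},
which expresses that a function has at least as many saddles of index one as
local minima, up to a boundary term. Applied to $v-\frac k2|x|^2$ for all
$k\ge1$, it leads to an $L^{5/2}$ estimate for $\lambda_2$ (Lemma
\ref{middle}).
\item Two further choices of $\beta$ control the gaps $\lambda_1-\lambda_2$ and
$\lambda_2-\lambda_3$ (Lemmas \ref{mixed} and \ref{gap}). Together these
estimates absorb the localization errors (Lemma \ref{uniform}).
\end{itemize}
We pass to the limit in Section 4. The proofs of Lemmas \ref{identity} and
\ref{morse} are given in Section 5.

Two ingredients have close precedents. We use the divergence structure of
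$(\Delta v)^2-|D^2v|^2$ and the fact that
$|D^2v\,Dv|^2-\Delta v\,\Delta_\infty v$ involves only $2\times2$ minors of
$D^2v$. This pair of observations was exploited in the plane in
\cite{kzz1,kzz2}, and in higher dimensions in \cite{dpzz}. Integrals of the
Hessian determinant over regions of fixed index were studied by \v Sver\'ak
\cite{sv}. Morse theory was applied to gradient maps by Guerra--Tione
\cite{gt}, and was combined with the area formula by Guerra \cite{g}. The
pairing of minima with saddles behind Lemma \ref{morse} is classical; what we
need is a boundary term that is quadratic and independent of $k$.

Throughout, $C\ge1$ denotes a constant that depends only on $N$ and may change
from line to line. We write $h_\pm=\max\{\pm h,0\}$ and
$P:P'=\operatorname{tr}(PP')$ for symmetric matrices. Unless a measure is
indicated, integrals are taken with respect to $dx\,dt$.

\section{Some facts for the approximation equations}

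From now until Section 4 we assume that $n=3$ and
$\overline{Q_4}\subset\Omega$. For $\eps\in(0,1/2)$ let $f^\eps$ and $g^\eps$
be space-time mollifications of $f$ and $u$ at scale $\eps$. On $Q_3$ we have
$|g^\eps|,|f^\eps|,|Df^\eps|\le N$, and $\int_{Q_3}|D^2f^\eps|\le N$. Consider
the problem
\begin{equation}\label{app}
v_t-\Delta_\infty v-\eps\Delta v=f^\eps\ \text{ in }Q_3,\qquad
v=g^\eps\ \text{ on }\partial_pQ_3,
\end{equation}
where $\partial_p$ denotes the parabolic boundary. For a smooth solution $v$ we
put
\[
p=Dv,\qquad M=D^2v,\qquad A=Mp,\qquad a=p\otimes p+\eps I,
\]
and we denote the linearized operator by
$\cL=\partial_t-a:D^2-2A\cdot D$.

\begin{lem}\label{approx}
Problem \eqref{app} has a solution
$u^\eps\in C^\infty(Q_3)\cap C^0(\overline{Q_3})$. As $\eps\to0$ we have
$u^\eps\to u$ uniformly in $Q_2$. Moreover $|Du^\eps|\le L$ in $Q_2$, where $L$
depends only on $N$.
\end{lem}

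\begin{proof}
\emph{Existence.} We use the following classical fact; see
\cite[Chapter VI]{lsu} or \cite[Chapter XII]{l}. If $\tilde a(p)$ is smooth,
positive definite, and constant for large $|p|$, then the equation
$v_t-\tilde a(Dv):D^2v=f^\eps$ has a solution in
$C^\infty(Q_3)\cap C^0(\overline{Q_3})$ equal to $g^\eps$ on $\partial_pQ_3$.
Choose $\tilde a\ge\eps I$ with $\tilde a(p)=p\otimes p+\eps I$ for $|p|\le T$.

The maximum principle gives $|v|\le7N$. Since $\tilde a\ge\eps I$, the
functions $g^\eps\pm K(9-|x|^2)$ are a strict supersolution and a strict
subsolution for some $K$ independent of $T$. So $|v-g^\eps|\le K(9-|x|^2)$.
Comparing $v(x+h,t)$ with $v(x,t)$ on their common domain, and using
$|Df^\eps|\le N$, we obtain a bound for $|Dv|$ that depends on $\eps$ but not
on $T$. For large $T$, therefore, $v$ solves \eqref{app}.

\emph{Convergence.} Fix $(x_0,t_0)\in\partial_pQ_3$ and $\delta>0$, and let
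$d=|x-x_0|$. Set
\[
w=\delta+Kd^{1/2}+K(t-t_0)^2\ \text{ if }|x_0|=3,\qquad
w=\delta+Kd^2+K'(t+3)\ \text{ otherwise.}
\]
In the first case
$w_t-\Delta_\infty w-\eps\Delta w\ge d^{-5/2}(K^3/16-6K)-12K$ in $Q_3$. In both
cases we can choose $K$, and then $K'$, independently of small $\eps$ so that
$w_t-\Delta_\infty w-\eps\Delta w>N$ in $Q_3$ and $|g^\eps-u(x_0,t_0)|\le w$ on
$\partial_pQ_3$. Hence $|u^\eps-u(x_0,t_0)|\le w$ in $Q_3$. It follows that the
upper and lower relaxed limits of $u^\eps$ agree with $u$ on $\partial_pQ_3$.
They are a viscosity subsolution and a viscosity supersolution of \eqref{eq}.
By the comparison principle both equal $u$; see \cite[Sections 6 and 8]{cil}.
This gives the uniform convergence in $Q_2$.

\emph{Gradient bound.} We use Bernstein's method as in \cite{esm}. Write
$v=u^\eps$. From $\cL v_k=f^\eps_k$ and $\cL v=f^\eps-2A\cdot p$ we get
\[
\cL|p|^2\le2N|p|-2|A|^2,\qquad \cL v^2\le C+C|A||p|-2|p|^4 .
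\]
Let $\zeta\in C_c^\infty(Q_3)$ satisfy $0\le\zeta\le1$ and $\zeta=1$ on $Q_2$,
and put $w=\zeta^2|p|^2+\Lambda v^2$ with $\Lambda\ge1$. Where $\zeta>0$ and
$|p|\ge1$,
\begin{align*}
\cL w&\le-2\zeta^2|A|^2+C\zeta|A||p|^2+C|p|^4+C\Lambda(1+|A||p|)-2\Lambda|p|^4\\
&\le(C_0-2\Lambda)|p|^4+C_0\Lambda^2\zeta^{-2}|p|^2 ,
\end{align*}
with $C_0=C_0(N)\ge1$. Take $\Lambda=C_0$. At a maximum point of $w$ in
$\overline{Q_3}$, either $\zeta=0$, or $|p|\le1$, or $\cL w\ge0$ and the last
inequality applies. In each case $\zeta^2|p|^2\le C$ at that point, so
$w\le C$ everywhere.
\end{proof}

\section{Uniform estimates for the approximation equations}

Fix $\eps$ and write $v=u^\eps$. The eigenvalues
$\lambda_1\ge\lambda_2\ge\lambda_3$ of $M$ are locally Lipschitz functions in
$Q_3$. Let $\sigma_1=\Delta v$, $\sigma_2$ and $\sigma_3=\det M$ be their
elementary symmetric polynomials, and set
\[
\mu=\lambda_2,\qquad \nu=(1+\mu^2)^{1/2},\qquad
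y=\lambda_1-\lambda_2\ge0,\qquad z=\lambda_2-\lambda_3\ge0 .
\]
Then
\begin{equation}\label{alg}
\sigma_1=3\mu+y-z,\qquad
\lambda_1\lambda_3=-yz+\mu\sigma_1-2\mu^2,\qquad
\sigma_2=-yz+2\mu\sigma_1-3\mu^2 .
\end{equation}
Errors will be measured by
\[
Y=1+|M|+|\lambda_1\lambda_2|+|\lambda_1\lambda_3|+|\lambda_2\lambda_3|.
\]
Since $\mu^2\le\max\{|\lambda_1\lambda_2|,|\lambda_2\lambda_3|\}$, we have
\begin{equation}\label{Y}
C^{-1}Y\le\nu(\nu+y+z)+yz\le CY .
\end{equation}
The function $-v$ solves the same equation with source $-f^\eps$. Passing from
$v$ to $-v$ changes the sign of $\mu$, exchanges $y$ and $z$, and preserves
$a$, $\nu$ and $Y$. We refer to this as \emph{symmetry}.

For a locally Lipschitz function $h$ put
\[
Xh=p\cdot Dh,\qquad |Dh|_a^2=aDh\cdot Dh=(Xh)^2+\eps|Dh|^2 .
\]
As $\dv p=\sigma_1$, we have
\begin{equation}\label{ibp}
\int\phi\,Xh=-\int h\,(\sigma_1\phi+X\phi)\qquad\forall\phi\in C_c^\infty(Q_3).
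\end{equation}
Direct differentiation also gives
\begin{equation}\label{div}
\dv a=A+\sigma_1p,\qquad
\dv(p\otimes p-|p|^2I)=\sigma_1p-A,\qquad
\dv(\sigma_1p-A)=2\sigma_2 .
\end{equation}

Given $\beta\in C^2(\R^3)$, we denote its partial derivatives by $\beta_i$ and
$\beta_{ij}$, and we evaluate all of them at
$(\lambda_1,\lambda_2,\lambda_3)$. Define
\begin{gather*}
m_\beta=\sum_i\lambda_i\beta_i-\beta,\qquad
\cP_\beta=2\sigma_3\sum_i\beta_i-2m_\beta\sigma_2,\\
\cD_\beta=\sum_{i,j}\beta_{ij}\big(aD\lambda_i\cdot D\lambda_j
+2\lambda_i^2X\lambda_j\big).
\end{gather*}
Our two main tools are the next two lemmas, which are proved in Section 5.

\begin{lem}\label{identity}
There are signed Radon measures $\varrho_1,\varrho_2,\varrho_3$ in $Q_3$ with
\begin{equation}\label{rho}
\varrho_1\le|D^2f^\eps|,\qquad \varrho_3\ge-|D^2f^\eps|,\qquad
\varrho_1+\varrho_2+\varrho_3=\Delta f^\eps,
\end{equation}
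such that for all $\beta\in C^2(\R^3)$ and $\phi\in C_c^\infty(Q_3)$,
\begin{align}\label{id}
\int\phi\,\cD_\beta={}&\int\phi\,\cP_\beta+\sum_i\int\phi\beta_i\,d\varrho_i
+\int\beta\,(\phi_t+a:D^2\phi)\nonumber\\
&+2\int\Big[\sum_i\beta_i\lambda_i(\sigma_1-\lambda_i)-m_\beta\sigma_1\Big]X\phi .
\end{align}
\end{lem}

\begin{lem}\label{morse}
Let $w$ be smooth near $\overline{B_r}\subset\R^3$ with $|Dw|\le L$ in $B_r$,
and let $\lambda_1\ge\lambda_2\ge\lambda_3$ be the eigenvalues of $D^2w$. Then
for every $k>0$,
\[
\int_{B_r\cap\{\lambda_2>k\}}\det(D^2w-kI)\,dx
\le6L\int_{\partial B_r\cap\{\lambda_2\ge k\}}\lambda_1\lambda_2\,d\mathcal H^2 .
\]
\end{lem}

In Lemmas \ref{basic}--\ref{gap} we fix $1\le r<R\le2$ and a cut-off function
$\phi(x,t)=\xi(|x|)\chi(t)\in C_c^\infty(Q_R)$ such that
\begin{equation}\label{cut}
0\le\xi,\chi\le1,\qquad \xi'\le0,\qquad
|D\phi|+|D^2\phi|+(\phi_t)_+\le C(R-r)^{-2}.
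\end{equation}
No bound is imposed on $(\phi_t)_-$. We set
\[
E=(R-r)^{-2}\int_{Q_R}Y .
\]
Note that $1\le E<\infty$. We call $\beta\in C^2(\R^3)$ \emph{admissible} if
\[
\beta\ge0,\qquad|\beta_i|\le C,\qquad|m_\beta|\le C\nu
\qquad\text{on }\{\lambda_1\ge\lambda_2\ge\lambda_3\}.
\]

\begin{lem}\label{basic}
For every admissible $\beta$ and every $k>0$,
\begin{gather}
\int\phi\,\cD_\beta+\int\beta\,(\phi_t)_-\le\int\phi\,\cP_\beta+CE,\label{b1}\\
\int_{\{\mu>k\}}\phi\,(\sigma_3-k\sigma_2+k^2\sigma_1-k^3)\le CE,\label{b2}\\
\int\phi\,Y\le C\int\phi\,\nu(\nu+y+z)+C(R-r)^{-2}.\label{b3}
\end{gather}
\end{lem}

\begin{proof}
If $\beta$ is admissible, then $\beta\le CY$, and the bracket in \eqref{id} is
bounded in absolute value by $CY$. Hence
\begin{equation}\label{b0}
\int\phi\,\cD_\beta+\int\beta\,(\phi_t)_-
\le\int\phi\,\cP_\beta+\sum_i\int\phi\beta_i\,d\varrho_i+CE .
\end{equation}
The function $\beta=\lambda_1-\lambda_3$ is admissible and has
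$\cD_\beta=\cP_\beta=0$. Thus $\int\phi\,d(\varrho_3-\varrho_1)\le CE$. By
\eqref{rho} and $\int_{Q_3}|D^2f^\eps|\le N$, this implies
$\int\phi\,d|\varrho_i|\le CE$ for $i=1,3$, and then for $i=2$. Now \eqref{b1}
follows from \eqref{b0}.

To get \eqref{b2}, apply Lemma \ref{morse} to $v(\cdot,t)$ in $B_\rho$,
multiply by $-\xi'(\rho)\chi(t)\ge0$, and integrate in $\rho$ and $t$. The
resulting right hand side is at most $6L\int|D\phi|\,Y$.

Finally, \eqref{div} gives
$2\int\phi\,\sigma_2=\int(p\otimes p-|p|^2I):D^2\phi$, which is bounded in
absolute value by $C(R-r)^{-2}$. The last formula in \eqref{alg} therefore
bounds $\int\phi\,yz$ by the right hand side of \eqref{b3}. We conclude by
\eqref{Y}.
\end{proof}

We first estimate the middle eigenvalue. This is the only step that uses the
Morse inequality.

\begin{lem}\label{middle}
We have
\[
\int\phi\,\big(\nu^{5/2}+\nu^{1/2}yz+\nu^{-3/2}|D\mu|_a^2\big)
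+\int(|\mu|-1)_+(\phi_t)_-\le CE .
\]
\end{lem}

\begin{proof}
Choose $b\in C^2(\R)$ with $b=0$ on $(-\infty,-1]$, $b''>0$ on $(-1,\infty)$,
$b'(1)=1/4$, and $b''(s)=s^{-3/2}$ for $s\ge1$. Let
$G(s)=\int_{-1}^s\tau^2b''(\tau)\,d\tau$. There are constants $c_0,c_1$ such
that, for $s\ge1$,
\[
b'(s)=\tfrac94-2s^{-1/2},\qquad sb'(s)-b(s)=2s^{1/2}+c_0,\qquad
G(s)=\tfrac23s^{3/2}+c_1 .
\]
In particular $\beta=b(\lambda_2)$ is admissible. Put
\[
K=\int\phi\,b''(\mu)|D\mu|_a^2+\int b(\mu)(\phi_t)_- ,
\]
and, with all five integrals taken over $\{\mu>1\}$,
\begin{gather*}
H=\int\phi\,\mu^{5/2},\qquad S=\int\phi\,\mu^{3/2}\sigma_1,\qquad
W=\int\phi\,\mu^{1/2}yz,\\
V=\int\phi\,\sigma_3,\qquad
T=\int\phi\,(\mu^{-1/2}\sigma_3+\mu^{1/2}\sigma_2).
\end{gather*}
By \eqref{alg},
\begin{equation}\label{s0}
T=-2W+3S-5H .
\end{equation}
By \eqref{ibp} with $h=G(\mu)$,
\begin{equation}\label{s1}
\Big|2\int\phi\,b''(\mu)\mu^2X\mu+\tfrac43S\Big|\le CE .
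\end{equation}
On $\{\mu\le-1\}$ we have $\cP_\beta=0$, and on $\{|\mu|\le1\}$ we have
$|\cP_\beta|\le CY$. So \eqref{b1} and \eqref{s1} yield
\begin{equation}\label{s2}
K\le\tfrac43S+\tfrac92V-4T+CE .
\end{equation}

Next multiply \eqref{b2} by $k^{-3/2}$ and integrate over $k\in(1,\infty)$. For
$\mu>1$,
\begin{align*}
\int_1^\mu\frac{\sigma_3-k\sigma_2+k^2\sigma_1-k^3}{k^{3/2}}\,dk
={}&2(1-\mu^{-1/2})\sigma_3-2(\mu^{1/2}-1)\sigma_2\\
&+\tfrac23(\mu^{3/2}-1)\sigma_1-\tfrac25(\mu^{5/2}-1).
\end{align*}
By Fubini's theorem we obtain
\begin{equation}\label{s3}
2V\le2T-\tfrac23S+\tfrac25H+CE .
\end{equation}
Inserting \eqref{s3} into \eqref{s2}, and then using \eqref{s0}, we find
\[
K\le\tfrac12T-\tfrac16S+\tfrac9{10}H+CE=-W+\tfrac43S-\tfrac85H+CE .
\]
On the other hand, \eqref{s1} and
$2\mu^2|X\mu|\le\frac23(X\mu)^2+\frac32\mu^4$ give
$\frac43S\le\frac23K+\frac32H+CE$. Therefore
\[
\tfrac13K+W+\tfrac1{10}H\le CE .
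\]
Now $b''(\mu)\ge C^{-1}\nu^{-3/2}$ for $\mu\ge0$, and
$b(\mu)\ge\frac14(\mu-1)_+$. Also $\nu^{5/2}+\nu^{1/2}yz\le CY$ where
$|\mu|\le1$. This proves the estimate on $\{\mu\ge0\}$, and symmetry gives it
on $\{\mu\le0\}$.
\end{proof}

The next estimate improves on the products $\nu y$ and $\nu z$ that occur in
\eqref{b3}.

\begin{lem}\label{mixed}
We have $J:=\int\phi\,\nu^{3/2}(y+z)\le CE$.
\end{lem}

\begin{proof}
Let $\theta=(2-y/\nu)_+$ and $\beta=B(\mu,y):=\nu^{1/2}\theta^4$. This is a
$C^2$ function that vanishes for $y\ge2\nu$. For $y\ge0$ it satisfies
\begin{gather*}
|m_\beta|\le C\nu^{1/2},\qquad|\beta_i|\le C\nu^{-1/2},\\
B_{yy}=12\nu^{-3/2}\theta^2,\qquad|B_{y\mu}|\le C\nu^{-3/2}\theta^2,\qquad
|B_{\mu\mu}|\le C\nu^{-3/2}.
\end{gather*}
So $\beta$ is admissible. Where $\theta>0$ we have
$|\lambda_1|+|\lambda_2|\le C\nu$, and hence $|\sigma_2|\le C\nu|M|$ and
$|\sigma_3|\le C\nu^2|M|$. It follows that
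\[
|\cP_\beta|\le C\nu^{3/2}(\nu+y+z).
\]
Since $\beta$ does not depend on $\lambda_3$, we also have
\begin{align*}
\nu^{3/2}\cD_\beta
&\ge12\theta^2|Dy|_a^2-C\theta^2|Dy|_a(|D\mu|_a+\nu^2)
-C|D\mu|_a(|D\mu|_a+\nu^2)\\
&\ge6\theta^2|Dy|_a^2-C|D\mu|_a^2-C\nu^4 .
\end{align*}
As $\theta\ge1$ on $\{y<\nu\}$, inequality \eqref{b1} and Lemma \ref{middle}
give
\begin{equation}\label{t1}
\int_{\{y<\nu\}}\phi\,\nu^{-3/2}(Xy)^2\le C(J+E).
\end{equation}

Now let $F=\nu^{1/2}\min\{y,\nu\}$. Then $0\le F\le\nu^{3/2}\le CY$, and almost
everywhere
\[
|XF|\le C\nu^{1/2}\big(|Xy|\,\mathbf 1_{\{y<\nu\}}+|X\mu|\big).
\]
Write $\nu^{1/2}=\nu^{5/4}\nu^{-3/4}$. By \eqref{ibp}, the Cauchy--Schwarz
inequality, \eqref{t1} and Lemma \ref{middle},
\[
\int\phi\,F\sigma_1\le C(JE)^{1/2}+CE .
\]
Moreover
\[
F\sigma_1=F(y-z+3\mu)\ge\nu^{3/2}y-\nu^{1/2}yz-4\nu^{5/2}.
\]
Using Lemma \ref{middle} again, we get
$\int\phi\,\nu^{3/2}y\le C(JE)^{1/2}+CE$. By symmetry the same bound holds with
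$z$ in place of $y$. Thus $J\le C(JE)^{1/2}+CE$, and the lemma follows because
$J$ is finite.
\end{proof}

The exponent $3/2$ comes from an exact cancellation in the following lemma.

\begin{lem}\label{gap}
For every $k>1$,
\[
\int_{\{y\ge k\}}\phi\,y+\int_{\{z\ge k\}}\phi\,z\le Ck^{-1/2}E .
\]
\end{lem}

\begin{proof}
Let $\eta$ be continuous with compact support in $(1,k)$ and $0\le\eta\le1$.
Define $b\in C^2(\R)$ by $b''(s)=\eta(s)s^{-5/2}$ and $b=0$ on $[k,\infty)$.
Then $b\ge0$, $|b'|\le2/3$ and $|sb'-b|\le2$. Hence $\beta=b(y)$ is admissible,
with constants independent of $\eta$ and $k$. Since $\sum_i\beta_i=0$ and
$|m_\beta|\le2$, we have $|\cP_\beta|\le CY$. So \eqref{b1} gives
$\int\phi\,\cD_\beta\le CE$.

Let $G(s)=\int_0^s\tau^2b''(\tau)\,d\tau$, so that $0\le G(s)\le2s$ for
$s\ge0$. Because $\lambda_1^2-\lambda_2^2=y(y+2\mu)$,
\begin{align*}
\cD_\beta&\ge b''(y)\big[(Xy)^2+2y(y+2\mu)Xy\big]\\
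&=b''(y)\big[Xy+2y(y+\mu)\big]^2-2X(G(y))-4b''(y)y^2(y+\mu)^2 .
\end{align*}
Dropping the square and using \eqref{ibp}, we obtain
\[
\int\phi\,\big[2G(y)\sigma_1-4b''(y)y^2(y+\mu)^2\big]\le CE .
\]
By \eqref{Y}, both $G(y)(\sigma_1-y)=G(y)(3\mu-z)$ and
$b''(y)y^2(2y\mu+\mu^2)$ are bounded in absolute value by $CY$. Therefore
\[
\int\phi\,\big[2yG(y)-4y^4b''(y)\big]\le CE .
\]
Let $\eta$ increase to $\mathbf 1_{(1,k)}$. Then $G(y)$ tends to
$2(\min\{y,k\}^{1/2}-1)_+$, and the bracket tends to
\[
4k^{1/2}y\,\mathbf 1_{\{y\ge k\}}-4y\,\mathbf 1_{\{y>1\}} .
\]
Dominated convergence and $y\le CY$ give the estimate for $y$. The estimate for
$z$ follows by symmetry.
\end{proof}

We can now absorb $E$.

\begin{lem}\label{uniform}
With $C$ independent of $\eps$, we have
\begin{gather}
|Q_1\cap\{|M|>k\}|\le Ck^{-3/2}\qquad\forall k>0,\label{u1}\\
\int_{Q_1}(|A|^2+v_t^2)\le C,\qquad
\sup_{|t|<1}\int_{B_1}|M(x,t)|\,dx\le C.\label{u2}
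\end{gather}
\end{lem}

\begin{proof}
Put $\Theta(r)=\int_{Q_r}Y$. Given $1\le r<R\le2$, take $\phi$ as in
\eqref{cut} with $\phi=1$ on $Q_r$, and let $h>1$. By Lemmas \ref{middle} and
\ref{mixed},
\[
\int_{\{\nu>h\}}\phi\,\nu(\nu+y+z)\le Ch^{-1/2}E .
\]
By Lemma \ref{gap} with $k=h^3$,
\[
\int_{\{\nu\le h\}}\phi\,\nu(\nu+y+z)\le Ch\,(h+h^3+h^{-3/2}E).
\]
In view of \eqref{b3},
\[
\Theta(r)\le C_1h^{-1/2}(R-r)^{-2}\Theta(R)+C_1h^4+C_1(R-r)^{-2}
\]
with $C_1=C_1(N)\ge1$. Choosing $h=4C_1^2(R-r)^{-4}$, we arrive at
\[
\Theta(r)\le\tfrac12\Theta(R)+C(R-r)^{-16}\qquad\forall\,1\le r<R\le2 .
\]
Since $\Theta(2)<\infty$, the usual iteration \cite[Lemma 6.1]{gi} gives
$\Theta(3/2)\le C$.

From now on take $r=1$ and $R=3/2$, so that $E\le C$. As $|M|\le C(\nu+y+z)$,
estimate \eqref{u1} follows from Lemma \ref{middle}, Lemma \ref{gap} and
Chebyshev's inequality.

Next, in an eigenbasis of $M$ we have
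\[
|A|^2-\sigma_1\Delta_\infty v=\sum_i\lambda_i(\lambda_i-\sigma_1)p_i^2\le CY .
\]
By the equation, $|A|^2+\eps\sigma_1^2\le\sigma_1v_t+CY$ and $|v_t|\le CY$.
Integration by parts gives
\[
\int\phi\,\sigma_1v_t=\int\big(\tfrac12|p|^2\phi_t-v_tX\phi\big)\le CE .
\]
Thus $\int_{Q_1}(|A|^2+\eps\sigma_1^2)\le C$. Since
$v_t=A\cdot p+\eps\sigma_1+f^\eps$, the first bound in \eqref{u2} follows.

Finally, \eqref{b1} with $\beta=\lambda_1-\lambda_3$ and Lemma \ref{middle}
show that
\[
\int\big[y+z+(|\mu|-1)_+\big](\phi_t)_-\le C
\]
for every $\phi$ as in \eqref{cut}. Given $|t_0|<1$, take $\xi=1$ on $[0,1]$,
and let $\chi$ equal $1$ on $[-1,t_0]$ and decrease to $0$ on
$[t_0,t_0+\delta]$. Sending $\delta\to0$ gives the second bound in \eqref{u2}.
\end{proof}

\section{Proofs of Theorem \ref{main} and Corollary \ref{stat}}

\begin{proof}[Proof of Theorem \ref{main}]
If $n<3$, regard $u$ and $f$ as functions of three space variables. At a
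contact point, a test function has zero derivative in the added directions, so
$u$ is still a viscosity solution. We may thus assume $n=3$ and, after
translation and scaling, $\overline{Q_4}\subset\Omega$. Let $u^\eps$ be given
by Lemma \ref{approx}. That lemma implies $|Du|\le L$ in $Q_2$.

\emph{Proof of (i).} By \eqref{u1}, $D^2u^\eps$ is bounded in $L^s(Q_1)$ for
each $s<3/2$, and
\[
\int_Z|D^2u^\eps|\le C|Z|^{1/3}\qquad\text{for all measurable }Z\subset Q_1 .
\]
Since $u^\eps\to u$ uniformly, $D^2u^\eps\to D^2u$ weakly in $L^s(Q_1)$ for
$1<s<3/2$, and the last inequality holds for $D^2u$ as well. The choice
$Z=Q_1\cap\{|D^2u|>k\}$ gives \eqref{m1}.

\emph{Proof of (ii).} For $\phi\in C_c^\infty(Q_1)$,
\[
\int\phi\,|Du^\eps-Du|^2=-\int(u^\eps-u)\dv\big(\phi\,(Du^\eps-Du)\big)\to0 .
\]
The gradients are uniformly bounded, so $Du^\eps\to Du$ in $L^q(Q_1)$ for every
$q<\infty$. Combined with the weak convergence of the Hessians, this shows that
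\[
D^2u^\eps Du^\eps\to D^2u\,Du=\tfrac12D|Du|^2,\qquad
\Delta_\infty u^\eps\to\sum_{i,j}u_iu_ju_{ij}
\]
weakly in $L^1(Q_1)$. By \eqref{u2}, $u^\eps_t\to u_t$ weakly in $L^2(Q_1)$,
and \eqref{m2} holds. Since $\eps\Delta u^\eps\to0$ in $L^1(Q_1)$, passing to
the limit in \eqref{app} gives \eqref{eq} almost everywhere.

\emph{Proof of (iii).} For each $|t|<1$ we have
$u^\eps(\cdot,t)\to u(\cdot,t)$ uniformly in $B_1$. So \eqref{m3} follows from
\eqref{u2} and the lower semicontinuity of the total variation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stat}]
Regard $u$ and $f$ as functions on $U\times\R$ that do not depend on $t$. Then
$f$ satisfies \eqref{f}. A test function has zero time derivative at a contact
point, so $u$ is a viscosity solution of \eqref{eq}. Now apply Theorem
\ref{main}.
\end{proof}

\section{Proofs of Lemma \ref{identity} and Lemma \ref{morse}}

\begin{proof}[Proof of Lemma \ref{identity}]
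Differentiating \eqref{app} twice in space, we obtain the matrix equation
\begin{equation}\label{LM}
\cL M=2\big(M\,XM+XM\,M\big)+2M^3+D^2f^\eps .
\end{equation}
Define the distributions
\[
\varrho_i=\cL\lambda_i-4\lambda_iX\lambda_i-2\lambda_i^3,\qquad i=1,2,3 .
\]
Since $\sum_i\lambda_iX\lambda_i=\frac12X|M|^2=M:XM$, the trace of \eqref{LM}
gives $\sum_i\varrho_i=\Delta f^\eps$.

The function $\lambda_1=\max_{|e|=1}v_{ee}$ is locally semiconvex in $(x,t)$.
Hence its distributional Hessian is a measure with nonnegative singular part.
By Alexandrov's theorem, $\lambda_1$ is twice differentiable almost everywhere,
and its pointwise Hessian is the density of the absolutely continuous part
\cite[Sections 6.3 and 6.4]{eg}. At a point of twice differentiability, choose
a unit vector $e$ with $Me=\lambda_1e$. Then $\lambda_1-v_{ee}$ has a minimum
at that point. So the first derivatives of $\lambda_1$ and $v_{ee}$ agree
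there, and $D^2\lambda_1\ge D^2v_{ee}$. By \eqref{LM},
\[
\cL\lambda_1\le\cL v_{ee}=4\lambda_1X\lambda_1+2\lambda_1^3+f^\eps_{ee}
\]
at that point. The singular part of $-a:D^2\lambda_1$ is nonpositive, and
therefore $\varrho_1\le|D^2f^\eps|$. The same argument for the semiconcave
function $\lambda_3=\min_{|e|=1}v_{ee}$ gives $\varrho_3\ge-|D^2f^\eps|$. This
proves \eqref{rho}, and shows that all three $\varrho_i$ are Radon measures.

By \eqref{div}, $\cL h=h_t-\dv(aDh)+(\sigma_1p-A)\cdot Dh$. Thus
\[
\int\psi\,d\varrho_i=\int aD\lambda_i\cdot D\psi
+\int\psi\,\big[\partial_t\lambda_i+(\sigma_1p-A)\cdot D\lambda_i
-4\lambda_iX\lambda_i-2\lambda_i^3\big]
\]
for $\psi\in C_c^\infty(Q_3)$. By mollification this remains true for Lipschitz
$\psi$ with compact support. Taking $\psi=\phi\beta_i$ and summing over $i$, we
get
\begin{align}\label{p1}
\sum_i\int\phi\beta_i\,d\varrho_i
={}&\int\phi\sum_{i,j}\beta_{ij}\,aD\lambda_i\cdot D\lambda_j
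-\int\phi\sum_i\beta_i(4\lambda_iX\lambda_i+2\lambda_i^3)\nonumber\\
&+\int\big[aD\beta\cdot D\phi+\phi\,\partial_t\beta
+\phi\,(\sigma_1p-A)\cdot D\beta\big],
\end{align}
where $D\beta$ and $\partial_t\beta$ are derivatives of the composite function.
By \eqref{div}, the last integral equals
\[
-\int\beta\,\big(\phi_t+a:D^2\phi+2\sigma_1X\phi+2\sigma_2\phi\big).
\]
Let $\Gamma=\sum_i\beta_i\lambda_i^2$. Then
$4\sum_i\beta_i\lambda_iX\lambda_i
=2X\Gamma-2\sum_{i,j}\beta_{ij}\lambda_i^2X\lambda_j$.
Using \eqref{ibp} with $h=\Gamma$, we can rewrite \eqref{p1} as
\begin{align*}
\sum_i\int\phi\beta_i\,d\varrho_i
={}&\int\phi\,\cD_\beta-\int\beta\,(\phi_t+a:D^2\phi)
-2\int(\sigma_1\beta-\Gamma)X\phi\\
&-2\int\phi\,\Big[\sigma_2\beta
+\sum_i\beta_i(\lambda_i^3-\sigma_1\lambda_i^2)\Big].
\end{align*}
Each $\lambda_i$ is a root of the characteristic polynomial, that is,
$\lambda_i^3-\sigma_1\lambda_i^2=\sigma_3-\sigma_2\lambda_i$. So the last
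bracket equals $\frac12\cP_\beta$. Since
$\sigma_1\beta-\Gamma=\sum_i\beta_i\lambda_i(\sigma_1-\lambda_i)-m_\beta\sigma_1$,
we have proved \eqref{id}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{morse}]
Write $B=B_r$, and let $B'\supset\overline B$ be an open ball in which $w$ is
smooth. For $q\in\R^3$ put
\[
g_q(x)=w(x)-\tfrac k2|x|^2-q\cdot x,\qquad x\in B'.
\]

\emph{Step 1. Reduction to a count.} Let $N_j(q)$ be the number of
nondegenerate critical points of $g_q$ in $B$ with exactly $j$ negative
eigenvalues. The area formula for the map $x\mapsto Dw(x)-kx$ gives
\[
\int_{B\cap\{\lambda_2>k\}}\det(D^2w-kI)\,dx=\int_{\R^3}(N_0-N_1)\,dq .
\]
For $x\in\partial B$, let $P(x)$ be the restriction of the quadratic form
$D^2w(x)-kI$ to the tangent plane of $\partial B$. Set
\[
\Sigma=\{(x,s)\in\partial B\times[0,6L]:\ P(x)\ge(s/r)I\},\qquad
\Psi(x,s)=Dw(x)-kx-sx/r,
\]
and let $N_\partial(q)$ be the number of points of $\Sigma\cap\Psi^{-1}(q)$.
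On $\Sigma$ the Jacobian of $\Psi$ is $\det(P-(s/r)I)$. By eigenvalue
interlacing, at points of $\Sigma$ we have $\lambda_2\ge k$ and
$0\le\det(P-(s/r)I)\le\lambda_1\lambda_2$. The area formula now gives
\[
\int_{\R^3}N_\partial\,dq
\le6L\int_{\partial B\cap\{\lambda_2\ge k\}}\lambda_1\lambda_2\,d\mathcal H^2 .
\]
It therefore suffices to prove that
\begin{equation}\label{count}
N_0(q)\le N_1(q)+N_\partial(q)\qquad\text{for almost every }q .
\end{equation}

By Sard's theorem, for $q$ in an open set of full measure, $g_q$ has finitely
many critical points in $\overline B$, all nondegenerate and none on
$\partial B$. Locally these points are smooth functions $x_i(q)$, and
\[
D_q\big[g_q(x_i(q))-g_q(x_j(q))\big]=x_j(q)-x_i(q)\ne0\qquad(i\ne j).
\]
So for almost every $q$ the corresponding critical values are distinct. Fix
such a $q$ and write $g=g_q$.

\emph{Step 2. A set attached to each local minimum.} Let $x\in B$ be a local
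minimum of $g$. For $c>g(x)$, let $V(x,c)$ be the component of
$\{g<c\}\subset B'$ that contains $x$. Call $c$ \emph{good} if
$\overline{V(x,c)}\subset B$ and $g\ge g(x)$ on $V(x,c)$. The good levels form
a nonempty bounded interval. Let $c_x$ be its supremum, and set
\[
V_x=V(x,c_x)=\bigcup_{g(x)<c<c_x}V(x,c)\subset B .
\]
Then $g=c_x$ on $\partial V_x$. Since the critical values are distinct, $x$ is
the only minimum point of $g$ in $V_x$. In particular $V_x$ determines $x$. We
shall use the following observation.
\begin{itemize}
\item[$(*)$] There is no compact set $Z\subset B\cap\{g\le c_x\}$ that contains
$x$, is relatively open in $\{g\le c_x\}$, and satisfies $g\ge g(x)$ on $Z$.
\end{itemize}
Indeed, given such a set, choose an open $O$ with $Z\subset O\Subset B$ and
$\overline O\cap\{g\le c_x\}=Z$. For $c_x<c<\min_{\partial O}g$ we would have
$V(x,c)\subset O$, so that $c$ would be good.

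\emph{Step 3. Minima for which $\overline{V_x}$ meets $\partial B$.} Pick
$\hat x\in\partial V_x\cap\partial B$. As $Dg(\hat x)\ne0$, the set $\{g<c_x\}$
is connected in a suitable neighborhood of $\hat x$, and hence is contained
there in $V_x\subset B$. Thus $\hat x$ determines $V_x$, and so determines $x$.

It also follows that $\hat x$ is a local minimum of $g$ on $B'\setminus B$.
Therefore $Dg(\hat x)=s\hat x/r$ for some $s>0$, and the second order condition
along $\partial B$ reads $P(\hat x)\ge(s/r)I$. Since $q=Dw(x)-kx$,
\[
0\le g(\hat x)-g(x)\le2L|\hat x-x|-\tfrac k2|\hat x-x|^2 .
\]
Hence $k|\hat x-x|\le4L$, and
\[
s=|Dw(\hat x)-Dw(x)-k(\hat x-x)|\le6L .
\]
We conclude that $(\hat x,s)\in\Sigma\cap\Psi^{-1}(q)$. So there are at most
$N_\partial(q)$ minima of this kind.

\emph{Step 4. Minima for which $\overline{V_x}\subset B$.} No point of
$\partial V_x$ is a local minimum. By the implicit function theorem and the
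Morse lemma, each point of $\partial V_x$ has a neighborhood in which
$\{g\le c_x\}$ is the closure of $\{g<c_x\}$. In this neighborhood $\{g<c_x\}$
is connected, unless the point is a saddle of index one, in which case it has
two components. If $\partial V_x$ contained no such saddle, then
$Z=\overline{V_x}$ would contradict $(*)$. So $\partial V_x$ contains a saddle
$\hat x$ of index one, and $\hat x$ is the only critical point in $\overline B$
at level $c_x$.

Suppose that two minima $x$ and $x'$ of this kind, with $g(x)<g(x')$, give the
same saddle. Then $c_x=c_{x'}$, and the distinct sets $V_x$ and $V_{x'}$
contain the two local components at that saddle. Consequently
$Z=\overline{V_x}\cup\overline{V_{x'}}$ is relatively open in $\{g\le c_x\}$,
which again contradicts $(*)$. So there are at most $N_1(q)$ minima of this
kind.

Steps 3 and 4 prove \eqref{count}, and with it the lemma.
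\end{proof}

\end{document}
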